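\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cof}{cof}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Displacement convexity for martingale optimal transport}
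\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we prove a martingale counterpart of McCann's displacement convexity of the entropy, in every dimension. Any two probability measures $\mu$ and $\nu$ on $\R^d$ in the convex order with finite second moments are joined by a continuous martingale whose covariance is convex in time and whose entropy power stays above the linear interpolation of the entropy powers of $\mu$ and $\nu$. This martingale minimises the specific entropy cost. When that cost is finite, its entropy power is concave in time, which extends Costa's inequality from the heat flow to martingale transport. No regularity of the marginals is assumed, and the exponent is optimal. Stretched Brownian motion does not have this property. The proof identifies the dual equation with a K\"ahler--Ricci flow, for which displacement convexity is Perelman's entropy formula. Two sharp entropy power inequalities for arbitrary martingale couplings follow.
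\end{abstract}

\section{Introduction}

For $d\in\N^*$, let $\mathcal P_2(\R^d)$ be the set of probability measures on $\R^d$ with finite second moment, endowed with the Wasserstein distance $W_2$. We write $\mu\le_{cx}\nu$ when every convex function has an integral under $\mu$ not greater than under $\nu$. The entropy of $\mu\in\mathcal P_2(\R^d)$ is $h(\mu)=-\int_{\R^d}f\log f\in[-\infty,+\infty)$ if $\mu$ has a density $f$, and $-\infty$ otherwise. Its entropy power is $N(\mu)=e^{2h(\mu)/d}$.

Let $\cX(\mu,\nu)$ be the set of continuous martingales $(X_t)_{t\in[0,1]}$, defined on arbitrary filtered probability spaces, such that $X_0\sim\mu$, $X_1\sim\nu$ and $\langle X\rangle_t=2\int_0^tA_\tau\,d\tau$ for some matrix-valued process $A$, which we call the rate of $X$. By Strassen's theorem \cite{Strassen} and the martingale representation theorem, this set is non-empty iff $\mu\le_{cx}\nu$. With $\ell(A)=\tr A-\log\det A-d\in[0,+\infty]$, we define
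\[
\cC(X)=\E\left[\int_0^1\ell(A_t)\,dt\right]\quad\text{and}\quad V(\mu,\nu)=\inf_{X\in\cX(\mu,\nu)}\cC(X).
\]
The marginals determine $\E[\int_0^1\tr A_t\,dt]$, so minimising $\cC$ means maximising $\E[\int_0^1\log\det A_t\,dt]$.

We prove that for all $\mu,\nu\in\mathcal P_2(\R^d)$ such that $\mu\le_{cx}\nu$, there exists $X\in\cX(\mu,\nu)$ such that $t\mapsto\Cov(X_t)$ is convex and
\begin{equation}\label{main}
\forall t\in[0,1],\quad N(X_t)\ge(1-t)N(\mu)+tN(\nu).
\end{equation}
When $V(\mu,\nu)<+\infty$, this martingale is the minimiser of $\cC$ and the function $t\mapsto N(X_t)$ is concave (Theorem \ref{thm:main}). If $\nu$ is not carried by a hyperplane, the finiteness of $V$ holds after an arbitrarily small dilation of $\nu$ (Remark \ref{rk:finite}). The exponent $2/d$ in the definition of $N$ cannot be increased. When $\nu$ is a Gaussian convolution of $\mu$, we recover the concavity of the entropy power along the heat flow, due to Costa \cite{Costa}. The choice of the interpolation matters. The mixtures $(1-t)\mu+t\nu$ violate \eqref{main} when $\mu$ is a Dirac mass and $\nu$ is Gaussian, and the entropy need not be concave along stretched Brownian motion, even for $d=1$ (Example \ref{ex:bass}).

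The question belongs to the search for a martingale which plays, for measures in the convex order, the role of the monotone coupling in optimal transport. On the line, Jourdain and Margheriti \cite{JM} built the inverse transform martingale coupling, which satisfies $\E[|X_1-X_0|]\le2W_1(\mu,\nu)$ and is continuous in its marginals. The stability of martingale optimal transport which they aimed at was proved for $d=1$ by Backhoff-Veraguas and Pammer \cite{BP} and by Wiesel \cite{Wiesel}. For $d\ge2$, Br\"uckerhoff and Juillet \cite{BJ} disproved both the stability and the inequality. In general dimension, canonical martingales have been obtained from dynamic problems, introduced by Tan and Touzi \cite{TT}, Huesmann and Trevisan \cite{HT}, and Backhoff-Veraguas, Beiglb\"ock, Huesmann and K\"allblad \cite{BBHK}. The latter proposed stretched Brownian motion as the analogue of McCann's interpolation. Its structure is described in \cite{BBST} and \cite{BHP}. Much of the use of McCann's interpolation, however, comes from the convexity of $-h$ along it \cite{McCann}, on which the functional inequalities of \cite{OV} and the curvature bounds of \cite{LV,Sturm} rest. This convexity was extended to Schr\"odinger bridges by L\'eonard \cite{Leonard}, and Tamanini \cite{Tamanini} generalised Costa's inequality to them. These bridges have a fixed volatility and a controlled drift. To our knowledge, no such result was available for martingale transport between general marginals.

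Up to normalisation, $\cC$ is the integral form of the specific relative entropy of Gantert \cite{Gantert}. For its role in transport problems, we refer to F\"ollmer \cite{Follmer} and to Benamou, Chazareix and Loeper \cite{BCL}. Backhoff-Veraguas and Beiglb\"ock \cite{BB} minimised it for a two-point target. Backhoff, Wang and Zhang \cite{BWZ} treated the vertices of a simplex by means of a Monge--Amp\`ere equation.

In Section \ref{sec:family} we study the martingale diffusions with rate $a=(D^2w)^{-1}$, where $w$ is convex in space, has a periodic Hessian and solves
\begin{equation}\label{flow}
\partial_tw+\log\det D^2w=0.
\end{equation}
In reversed time, \eqref{flow} is the K\"ahler--Ricci flow on a complex torus, for metrics which do not depend on the imaginary coordinates. If $\rho$ is the density of the diffusion, then $\rho\det a$ solves the conjugate heat equation of this flow. By Perelman's monotonicity formula \cite{Perelman}, $\int\rho\log(\rho\det a)$ is convex in time; see Li and Li \cite{LL} for the corresponding entropy power. The key observation is that $\log\det a(t,X_t)$ is a martingale. Hence this entropy, taken with respect to a moving volume, differs from $\int\rho\log\rho$ by a constant. We derive the formula directly, so no Riemannian geometry is needed. It only applies for $t<1$, because the terminal value of $w$ is merely convex, and semicontinuity of the entropy at $t=1$ goes in the wrong direction. The main analytic step is to exclude a jump of the entropy at that time.

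In Section \ref{sec:interpolation} we let the period tend to infinity and prove \eqref{main}. We deduce that for a martingale coupling $(X,Y)$ in which $Y$ is $\kappa$-uniformly log-concave,
\[
\E[|Y-X|^2]\le\frac d\kappa\left(1-\frac{N(X)}{N(Y)}\right),
\]
together with a reverse inequality. In Section \ref{sec:uniqueness} we show that the periodic diffusions converge to any minimiser of finite cost. The minimiser is therefore unique, and \eqref{main} holds on every subinterval. The Appendix contains the a priori estimates for \eqref{flow}.

Throughout, $h(X)$ and $N(X)$ refer to the law of $X$, symmetric matrices are compared as quadratic forms, and $A:A'=\tr(AA')$. Unless stated otherwise, $C$ is a constant which depends only on $d$ and may change from line to line. When a time $t<1$ is given, $s$ stands for $1-t$. We will use the bounds
\begin{equation}\label{coercive}
\ell(A)\ge\tfrac12\tr A-d\log2\quad\text{and}\quad|\log\det A|\le C(1+\ell(A)).
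\end{equation}

\section{A family of periodic martingale diffusions}\label{sec:family}

\subsection{A simple example}\label{sec:example}

Let $\mu\in\mathcal P_2(\R^d)$ and $\nu=\mu*\mathcal N_d(0,\Sigma)$ with $\Sigma$ positive definite. Every $X\in\cX(\mu,\nu)$ satisfies $\E[\int_0^1A_t\,dt]=\Sigma/2$. Since $\ell$ is strictly convex, the only minimiser of $\cC$ is $X_t=X_0+\Sigma^{1/2}B_t$, where $B$ is a Brownian motion independent of $X_0$. The concavity of $t\mapsto N(X_t)$ is then Costa's inequality. For $\mu=\mathcal N_d(0,\Sigma_0)$ we have $N(X_t)=2\pi e\det(\Sigma_0+t\Sigma)^{1/d}$, and it reduces to Minkowski's determinant inequality. This example corresponds to the solutions of \eqref{flow} which are quadratic in space.

\subsection{Definition}

Let $L>0$ and $\T=\R^d/L\Z^d$. Functions on $\T$ are identified with periodic functions on $\R^d$. Let $\cK$ be the set of $\psi\in C(\T)$ such that $x\mapsto\psi(x)+|x|^2/2$ is convex. If such a $\psi$ is smooth, then along the $i$-th coordinate $\partial_i\psi$ has zero mean and a derivative not smaller than $-1$, so $|\partial_i\psi|\le L$. By mollification, all elements of $\cK$ are $\sqrt dL$-Lipschitz.

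To a smooth function $w(t,x)$ with $D^2w>0$ we associate
\[
a=(D^2w)^{-1},\qquad m=\log\det a,\qquad|\xi|_{t,x}^2=\xi\cdot D^2w(t,x)\xi,\qquad S=a^{ip}a^{jq}a^{kr}w_{ijk}w_{pqr},
\]
where lower indices on $w$ denote space derivatives and repeated indices are summed.

\begin{prop}\label{prop:flow}
To each $\psi\in\cK$ one can associate a continuous function $u^\psi$ on $(-\infty,1]\times\T$, with $u^\psi(1,\cdot)=\psi$, such that for $t<1$ the function $w=u^\psi+|x|^2/2$ is smooth, satisfies $D^2w>0$ and solves \eqref{flow}. Adding a constant to $\psi$ adds the same constant to $u^\psi$, and the following properties hold.
\begin{enumerate}[(i)]
\item $\|u^\psi-u^{\psi'}\|_\infty\le\|\psi-\psi'\|_\infty$. If $\psi_n\to\psi$ uniformly, then $u^{\psi_n}\to u^\psi$ in $C^\infty([0,T]\times\T)$ for all $T<1$.
\item $S(t,x)\le2d/s$ for all $t<1$ and $x\in\R^d$.
\item There exists $c\in(0,1/2)$, depending only on $d$, such that for all $t<1$ and $x\in\R^d$ the matrix
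\begin{equation}\label{rescale}
\widetilde a(\theta,z)=a(t,x)^{-1/2}\,a\big(t+s\theta,\,x+\sqrt s\,a(t,x)^{1/2}z\big)\,a(t,x)^{-1/2}
\end{equation}
satisfies $I/4\le\widetilde a\le4I$ on $\{|\theta|\le c,|z|\le c\}$. On this set, each derivative of $\widetilde a$ is bounded by a constant depending only on $d$ and on its order.
\end{enumerate}
\end{prop}

The proof is given in Section \ref{sec:appendix}. It is essential that the bounds in $(ii)$ and $(iii)$ depend neither on $\psi$ nor on $L$.

Let $\cL=\partial_t+a:D^2$. Equation \eqref{flow} reads $\partial_tw=m$. From this equation and its first derivatives in space and time, we get
\begin{equation}\label{identities}
\cL u^\psi=-\ell(a),\qquad\cL w=m+d,\qquad\cL\nabla w=0,\qquad\cL m=0,\qquad\cL(x\cdot\nabla w)=2d.
\end{equation}

We call \emph{periodic diffusion} associated with $\psi$ a solution of
\[
dX_t=\sqrt{2a(t,X_t)}\,dB_t,\quad t\in[0,1),
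\]
with a square integrable initial condition. For each $T<1$, the coefficient is smooth, periodic and uniformly elliptic on $[0,T]\times\R^d$, so the equation has a unique strong solution. By It\^o's formula and \eqref{identities}, $\E[\int_0^1\ell(a(t,X_t))\,dt]\le2\|u^\psi\|_\infty$. In view of \eqref{coercive}, $X$ extends to a continuous square integrable martingale on $[0,1]$. Since $t\mapsto\E[\tr a(t,X_t)]$ is integrable,
\begin{equation}\label{liminf}
\liminf_{t\to1}\,s\,\E[\tr a(t,X_t)]=0.
\end{equation}
We write $\PP_{t,x}$ and $\E_{t,x}$ when the diffusion starts from $x$ at time $t$.

\subsection{Optimality property}

The first proposition shows that a periodic diffusion minimises $\cC$ among the martingales which have the same initial and terminal laws modulo $L\Z^d$. The second one shows that these laws can be prescribed.

\begin{prop}\label{prop:verif}
Let $\psi\in\cK$ and let $Y$ be a continuous square integrable martingale with rate $\alpha$. Then
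\begin{equation}\label{verif}
\cC(Y)=\E[u^\psi(0,Y_0)]-\E[\psi(Y_1)]+\E\left[\int_0^1\ell\big(a(t,Y_t)^{-1}\alpha_t\big)\,dt\right].
\end{equation}
The last term is nonnegative, and vanishes when $Y$ is a periodic diffusion associated with $\psi$.
\end{prop}

\begin{proof}
We have $\ell(\alpha)+\partial_tu^\psi+\alpha:D^2u^\psi=\ell(\alpha)+m+\alpha:a^{-1}-\tr\alpha=\ell(a^{-1}\alpha)$. This is nonnegative since $a^{-1}\alpha$ is similar to a positive semidefinite matrix. We apply It\^o's formula on $[0,T]$ and let $T\to1$, using monotone convergence and the uniform continuity of $u^\psi$.
\end{proof}

\begin{prop}\label{prop:exist}
Let $\mu,\nu\in\mathcal P_2(\R^d)$. There exists $\psi\in\cK$ such that the associated periodic diffusion with $X_0\sim\mu$ satisfies $\E[\varphi(X_1)]=\int\varphi\,d\nu$ for all $\varphi\in C(\T)$.
\end{prop}

Its proof uses the next lemma, which controls the diffusion up to the terminal time.

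\begin{lemma}\label{lem:terminal}
Let $\psi\in\cK$. For all $t\in[0,1)$ and $x\in\R^d$,
\begin{equation}\label{conc}
\E_{t,x}[|X_1-x|_{t,x}]\le C\sqrt s,\quad\text{hence}\quad\E_{t,x}[|X_1-x|]\le C\sqrt{s\tr a(t,x)}.
\end{equation}
Moreover, almost surely, $X_1$ is not the midpoint of a nontrivial segment on which $w(1,\cdot)$ is affine.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:terminal}]
Let $y,z\in\R^d$ and $\tau\in(t,1)$. By convexity, $w(\tau,y)\ge w(\tau,X_\tau)+\nabla w(\tau,X_\tau)\cdot(y-X_\tau)$. We take the expectation under $\PP_{t,z}$, use \eqref{identities} and let $\tau\to1$. This gives
\begin{equation}\label{tangent}
w(1,y)\ge w(t,z)+\nabla w(t,z)\cdot(y-z)+s(m(t,z)-d).
\end{equation}
Let $\Gamma(y)=w(1,y)-w(t,x)-\nabla w(t,x)\cdot(y-x)-s\,m(t,x)$. By \eqref{identities} again, $\E_{t,x}[\Gamma(X_1)]=sd$.

Write $y=x+\lambda\sqrt s\,\xi$ with $\lambda\ge0$ and $|\xi|_{t,x}=1$. If $\lambda\le c$, then \eqref{tangent} with $z=x$ gives $\Gamma(y)\ge-sd$. If $\lambda>c$, we choose $z=x+c\sqrt s\,\xi$. By Proposition \ref{prop:flow} $(iii)$, $\xi\cdot D^2w(t,\cdot)\xi\ge1/4$ on the segment $[x,z]$ and $m(t,z)\ge m(t,x)-d\log4$. So $\Gamma(y)\ge cs(\lambda-c)/4-sd(1+\log4)$. In both cases,
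\begin{equation}\label{cone}
\Gamma(y)\ge\frac c4\sqrt s\,|y-x|_{t,x}-Cs.
\end{equation}
Taking $y=X_1$ and the expectation, we obtain \eqref{conc}.

Let $\beta(y)$ be the supremum of $|\xi|$ over the $\xi$ such that $w(1,\cdot)$ is affine on $[y-\xi,y+\xi]$. For such a $\xi$, the average of \eqref{cone} at $y-\xi$ and $y+\xi$ gives $\Gamma(y)\ge c\sqrt s\,|\xi|_{t,x}/4-Cs$. Hence $\E_{t,x}[\beta(X_1)]\le C\sqrt{s\tr a(t,x)}$. By the Markov property and \eqref{liminf}, $\E[\beta(X_1)]=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
For $\chi\in C(\T)$, let $\widehat\chi$ be such that $\widehat\chi+|x|^2/2$ is the convex envelope of $\chi+|x|^2/2$. A translation by a period changes the latter function by an affine one, so $\widehat\chi\in\cK$. The map $\chi\mapsto\widehat\chi$ is $1$-Lipschitz for the uniform norm. If $\widehat\chi(y)<\chi(y)$, then by Carath\'eodory's theorem the envelope is affine on a nontrivial segment centred at $y$.

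Let $J(\chi)=\int u^{\widehat\chi}(0,\cdot)\,d\mu-\int\chi\,d\nu$. This functional is continuous, invariant under addition of constants, and satisfies $J(\chi)\le J(\widehat\chi)$. Since $\{\psi\in\cK\mid\psi(0)=0\}$ is compact, $J$ attains its maximum over $C(\T)$ at some $\psi\in\cK$.

Let $\varphi\in C(\T)$. For $\lambda\in\R$, let $X^\lambda$ be the periodic diffusion associated with $\widehat{\psi+\lambda\varphi}$. We use the same Brownian motion and the same $X_0\sim\mu$ for all $\lambda$. By Lemma \ref{lem:terminal}, the functions $\widehat{\psi+\lambda\varphi}$ and $\psi+\lambda\varphi$ agree at $X^\lambda_1$ almost surely. We apply \eqref{verif} to $Y=X^\lambda$, first with $\widehat{\psi+\lambda\varphi}$ and then with $\psi$:
\[
\int u^{\widehat{\psi+\lambda\varphi}}(0,\cdot)\,d\mu=\cC(X^\lambda)+\E[\psi(X^\lambda_1)]+\lambda\E[\varphi(X_1^\lambda)]\ge\int u^\psi(0,\cdot)\,d\mu+\lambda\E[\varphi(X_1^\lambda)].
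\]
As $J(\psi+\lambda\varphi)\le J(\psi)$, we get $\lambda(\E[\varphi(X_1^\lambda)]-\int\varphi\,d\nu)\le0$.

For fixed $t<1$, Proposition \ref{prop:flow} $(i)$ shows that $X_t^\lambda\to X_t^0$ in $L^2$ as $\lambda\to0$. With \eqref{conc}, this yields $\limsup_{\lambda\to0}\E[|X_1^\lambda-X_1^0|]\le C(s\,\E[\tr a(t,X^0_t)])^{1/2}$. By \eqref{liminf}, $X_1^\lambda\to X_1^0$ in $L^1$. We conclude by letting $\lambda\to0$ from both sides.
\end{proof}

\subsection{Entropy inequality on the torus}

In this section, $X$ is a periodic diffusion such that $X_0$ modulo $L\Z^d$ has a smooth positive density on $\T$. For $t<1$, the density $\rho_t=\rho(t,\cdot)$ of $X_t$ modulo $L\Z^d$ is then smooth and positive, and solves $\partial_t\rho=\partial_i\partial_j(a^{ij}\rho)$. We set $H(t)=\int_\T\rho_t\log\rho_t$.

\begin{prop}\label{prop:torus}
Suppose that $X_1$ modulo $L\Z^d$ has a bounded density $\rho_1$. Then $t\mapsto e^{-2H(t)/d}$ is continuous and concave on the closed interval $[0,1]$.
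\end{prop}

The proof rests on two lemmas. The first one is Perelman's formula in our setting. Its statement involves $r=\log\rho$ and the vector field $b=a\nabla(r+m)$, whose Jacobian matrix is denoted by $Db$.

\begin{lemma}\label{lem:perelman}
On $[0,1)$, we have $\partial_t\rho=\dv(\rho b)$ and
\begin{align}
H'&=\int_\T\rho\,\tr(aD^2r)=-\int_\T\rho\,b\cdot\nabla r=\int_\T\rho\,\dv b,\label{H1}\\
H''&=\int_\T\rho\,\Big(\tr\big((aD^2r)^2\big)+\tr\big((Db)^2\big)\Big)\ge\frac1d\int_\T\rho\,\Big(\big(\tr(aD^2r)\big)^2+(\dv b)^2\Big)\ge\frac2d(H')^2.\label{H2}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:perelman}]
We use Piola's identity: the rows of the cofactor matrix of a Hessian are divergence free. Let $U=\cof D^2w=e^{-m}a$ and $\eta=\rho e^m$, so that $\rho a=\eta U$. Then $\dv(\rho a)=U\nabla\eta=\rho b$ and $\partial_t\rho=\dv(\rho b)=U:D^2\eta$. Since $H'=\int_\T r\,\partial_t\rho$, integrations by parts give \eqref{H1}. Differentiating the first expression in \eqref{H1}, we get
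\begin{equation}\label{H2a}
H''=\int_\T\partial_t(\rho a):D^2r+\int_\T\frac{(\partial_t\rho)^2}\rho.
\end{equation}

The derivative of $\cof(D^2w+\varepsilon D^2\eta)$ at $\varepsilon=0$ is the periodic, divergence free matrix field
\[
\Sigma=e^{-m}\big((a:D^2\eta)\,a-a\,D^2\eta\,a\big)=(\partial_t\rho)\,a-\rho\,a\frac{D^2\eta}\eta a.
\]
Now $D^2\eta/\eta=D^2r+D^2m+\nabla(r+m)\otimes\nabla(r+m)$, and $\partial_tw=m$ implies $\partial_ta=-a\,D^2m\,a$. Hence $\Sigma=\partial_t(\rho a)-\rho\,aD^2r\,a-\rho\,b\otimes b$. As $\int_\T\Sigma:D^2r=0$,
\begin{equation}\label{H2b}
\int_\T\partial_t(\rho a):D^2r=\int_\T\rho\,\Big(\tr\big((aD^2r)^2\big)+b\cdot D^2r\,b\Big).
\end{equation}
On the other hand, $\partial_t\rho/\rho=\dv b+b\cdot\nabla r$ and $\dv(Db\,b)=b\cdot\nabla\dv b+\tr((Db)^2)$. Two integrations by parts give
\begin{equation}\label{H2c}
\int_\T\frac{(\partial_t\rho)^2}\rho=-\int_\T\rho\,\big(b\cdot\nabla\dv b+(Db\,b)\cdot\nabla r+b\cdot D^2r\,b\big)=\int_\T\rho\,\Big(\tr\big((Db)^2\big)-b\cdot D^2r\,b\Big).
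\end{equation}
The equality in \eqref{H2} follows from \eqref{H2a}, \eqref{H2b} and \eqref{H2c}.

Finally, $\partial_kb^i=a^{ij}(\partial_j\partial_k(r+m)-w_{jkl}b^l)$. So $Db$, like $aD^2r$, is the product of $a$ and a symmetric matrix, and has real eigenvalues. The first inequality in \eqref{H2} is the Cauchy--Schwarz inequality for the eigenvalues. The second one follows from Jensen's inequality and \eqref{H1}.
\end{proof}

\begin{lemma}\label{lem:endpoint}
If $X_1$ modulo $L\Z^d$ has a bounded density $\rho_1$, then $\|\rho_t\|_\infty\le C\|\rho_1\|_\infty$ for all $t\in[1/2,1)$, and $\rho_t\to\rho_1$ in $L^1(\T)$ as $t\to1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:endpoint}]
\emph{Step 1: pointwise bounds.} Let $t\in[1/2,1)$, $x\in\R^d$ and $E_R=\{y\mid|y-x|_{t,x}\le R\sqrt s\}$. Let $|\tau-t|\le cs$ and $y\in E_c$. Then $|\cdot|_{t,x}\le2|\cdot|_{\tau,y}$ by Proposition \ref{prop:flow} $(iii)$. By \eqref{conc}, there exists $R$, depending only on $d$, such that $\PP_{\tau,y}(X_1\in E_R)\ge1/2$. The transition kernel commutes with the translations by $L\Z^d$, so it maps the periodic measure $\rho_\tau(y)\,dy$ on $\R^d$ to $\rho_1(y)\,dy$. Therefore
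\[
\int_{E_c}\rho_\tau\le2\int_{E_R}\rho_1\le C\|\rho_1\|_\infty|E_c|.
\]
In other words, the nonnegative function $\widetilde\rho(\theta,z)=\rho(t+s\theta,x+\sqrt s\,a(t,x)^{1/2}z)$ has an integral not greater than $C\|\rho_1\|_\infty$ on $\{|\theta|\le c,|z|\le c\}$. On this set it solves $\partial_\theta\widetilde\rho=\partial_i\partial_j(\widetilde a^{ij}\widetilde\rho)$, whose coefficients are controlled by Proposition \ref{prop:flow} $(iii)$. The local maximum principle and the interior Schauder estimates for uniformly parabolic equations (Chapters IV and VI \cite{Lieberman}) bound $\widetilde\rho(0,z)+|\nabla\widetilde\rho(0,z)|$ by $C\|\rho_1\|_\infty$ for $|z|\le c/2$. So $\rho_t(x)\le C\|\rho_1\|_\infty$ and
\begin{equation}\label{lip}
\forall y\in E_{c/2},\quad|\rho_t(y)-\rho_t(x)|\le C\|\rho_1\|_\infty\frac{|y-x|_{t,x}}{\sqrt s}.
\end{equation}
In the rest of the proof, $t\ge1/2$ and $C$ may also depend on $L$ and $\|\rho_1\|_\infty$.

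\emph{Step 2: the rate is tight.} Since $\Delta w\ge0$ and $\int_\T\Delta w=dL^d$, Step 1 gives
\begin{equation}\label{laplace}
\E[\Delta w(t,X_t)]\le C.
\end{equation}
By \eqref{identities}, $m(t,X_t)$ is a martingale on $[0,1)$. As $-m\le\Delta w$, it is bounded in $L^1$. So it converges almost surely and its quadratic variation is finite:
\begin{equation}\label{qv}
\int_0^1(a\nabla m\cdot\nabla m)(\tau,X_\tau)\,d\tau<+\infty\quad\text{almost surely}.
\end{equation}
Moreover, $\tr a\le d\,e^m(\Delta w)^{d-1}$, so the family $(\tr a(t,X_t))_{t\in[1/2,1)}$ is tight.

\emph{Step 3: comparison of two nearby times.} Fix $\lambda\in(0,1)$ and let $t_\lambda=1-\lambda s$. Let us show that
\begin{equation}\label{slow}
\lim_{t\to1}\|\rho_t-\rho_{t_\lambda}\|_1=0.
\end{equation}
We have $b\cdot\nabla r\ge-\frac14a\nabla m\cdot\nabla m$, hence $|b\cdot\nabla r|\le b\cdot\nabla r+\frac12a\nabla m\cdot\nabla m$. By Lemma \ref{lem:perelman},
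\[
\|\partial_t\rho\|_1\le\int_\T\rho\,\big(|\dv b|+|b\cdot\nabla r|\big)\le\sqrt{dH''}-H'+\frac12\int_\T\rho\,a\nabla m\cdot\nabla m.
\]
We integrate in time and use the Cauchy--Schwarz inequality:
\begin{align*}
\|\rho_t-\rho_{t_\lambda}\|_1\le{}&\left(d\log(1/\lambda)\int_t^1(1-\tau)H''(\tau)\,d\tau\right)^{1/2}+\big(H(t)-H(t_\lambda)\big)\\
&+\frac12\E\left[\int_t^{t_\lambda}(a\nabla m\cdot\nabla m)(\tau,X_\tau)\,d\tau\right].
\end{align*}
The function $H$ is convex, and bounded by Step 1. So it has a finite limit at $1$ and $\int_0^1(1-\tau)H''(\tau)\,d\tau<+\infty$. Hence the first two terms tend to $0$. Since $\partial_km=-a^{ij}w_{ijk}$, we have $a\nabla m\cdot\nabla m\le dS$. By Proposition \ref{prop:flow} $(ii)$, the integral in the third term is not greater than $2d^2\log(1/\lambda)$. It tends to $0$ almost surely by \eqref{qv}, and dominated convergence proves \eqref{slow}.

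\emph{Step 4: conclusion.} Let $\delta\in(0,c^2/4)$. Let $k$ be a smooth probability density supported in the ball of radius $\delta\sqrt s$, with $\|\nabla k\|_1\le C/(\delta\sqrt s)$. Then
\[
\|\rho_t-\rho_1\|_1\le\|\rho_t-\rho_t*k\|_1+\|\rho_t-\rho_{t_\lambda}\|_1+\|(\rho_{t_\lambda}-\rho_1)*k\|_1+\|\rho_1*k-\rho_1\|_1.
\]
The second and fourth terms tend to $0$ as $t\to1$. The first one equals $2\int_\T(\rho_t-\rho_t*k)^+$. If $\Delta w(t,x)\le1/\delta$, then $|y-x|\le\delta\sqrt s$ implies $|y-x|_{t,x}\le\sqrt{\delta s}$, so $|\rho_t-\rho_t*k|(x)\le C\sqrt\delta$ by \eqref{lip}. The remaining $x$ have $\rho_t$-mass at most $C\delta$ by \eqref{laplace}. So the first term is at most $C\sqrt\delta$. For the third term, \eqref{conc} and the conditional Jensen inequality give
\[
\|(\rho_{t_\lambda}-\rho_1)*k\|_1\le C\,\E\left[1\wedge\frac{|X_1-X_{t_\lambda}|}{\delta\sqrt s}\right]\le C\,\E\left[1\wedge\frac{\sqrt{\lambda\tr a(t_\lambda,X_{t_\lambda})}}\delta\right].
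\]
By Step 2, this tends to $0$ with $\lambda$, uniformly in $t$. We let $t\to1$, then $\lambda\to0$, and finally $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:torus}]
On $[0,1)$, the second derivative of $e^{-2H/d}$ is $\frac2de^{-2H/d}(\frac2d(H')^2-H'')$, which is nonpositive by \eqref{H2}. By Lemma \ref{lem:endpoint} and dominated convergence, $H(t)\to H(1)$ as $t\to1$.
\end{proof}

\section{The entropic martingale interpolation}\label{sec:interpolation}

\subsection{Displacement convexity inequality}

We now return to the whole space and come to the main result.

\begin{thm}\label{thm:main}
Let $d\in\N^*$ and $\mu,\nu\in\mathcal P_2(\R^d)$ be such that $\mu\le_{cx}\nu$.
\begin{enumerate}[(i)]
\item There exists $X\in\cX(\mu,\nu)$ such that $\cC(X)=V(\mu,\nu)\in[0,+\infty]$, the map $t\mapsto\Cov(X_t)$ is convex, and
\[
\forall t\in[0,1],\quad N(X_t)\ge(1-t)N(\mu)+tN(\nu).
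\]
\item If $V(\mu,\nu)<+\infty$, then the minimiser $X$ of $\cC$ is unique in law and $t\mapsto N(X_t)$ is concave on $[0,1]$.
\end{enumerate}
For any $p>1$, both statements fail when $N$ is replaced by $N^p$.
\end{thm}

When $V(\mu,\nu)<+\infty$, we call $X$ the entropic martingale interpolation between $\mu$ and $\nu$. When $V(\mu,\nu)=+\infty$, we claim neither uniqueness nor concavity between intermediate times.

Before the proof, we give two consequences. The first one does not involve the dimension. It shows that two measures in the convex order which are close to a Gaussian law in relative entropy are joined by a continuous martingale which remains close to it.

\begin{cor}\label{cor:gauss}
Let $X$ be given by Theorem \ref{thm:main} and let $D(\cdot\,\|\,\gamma)$ be the relative entropy with respect to a nondegenerate Gaussian law $\gamma$. Then for all $t\in(0,1)$,
\[
D(X_t\,\|\,\gamma)\le(1-t)D(\mu\,\|\,\gamma)+tD(\nu\,\|\,\gamma).
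\]
If $V(\mu,\nu)<+\infty$, the left-hand side is convex in $t$.
\end{cor}

\begin{proof}[Proof of Corollary \ref{cor:gauss}]
Let $\Sigma$ be the covariance of $\gamma$. Up to an additive constant, $D(X_t\,\|\,\gamma)$ equals $-\frac d2\log N(X_t)+\frac12\Sigma^{-1}:\Cov(X_t)$, and $-\log$ is convex and decreasing.
\end{proof}

The second consequence holds for all martingale couplings.

\begin{cor}\label{cor:epi}
Let $(Z_0,Z_1)$ be square integrable with $\E[Z_1\mid Z_0]=Z_0$, let $v=\E[|Z_1-Z_0|^2]$ and let $\kappa>0$.
\begin{enumerate}[(i)]
\item If $Z_1$ has a density $e^{-\Phi}$ with $\Phi\in C^2(\R^d)$ and $D^2\Phi\ge\kappa I$, then $N(Z_0)\le(1-\kappa v/d)\,N(Z_1)$.
\item If $Z_0$ has a density $e^{-\Phi}$ with $\Phi\in C^2(\R^d)$ and $D^2\Phi\le\kappa I$, then $N(Z_1)\le(1+\kappa v/d)\,N(Z_0)$.
\end{enumerate}
In both cases, equality holds when $Z_0$ and $Z_1$ are isotropic Gaussian vectors and $D^2\Phi=\kappa I$.
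\end{cor}

\begin{proof}[Proof of Corollary \ref{cor:epi}]
Let $X$ be given by Theorem \ref{thm:main} $(i)$ for the laws of $Z_0$ and $Z_1$. By convexity of the covariance, $\E[|X_t|^2]\le\E[|X_0|^2]+tv=\E[|X_1|^2]-(1-t)v$. Since relative entropies are nonnegative, $h(X_t)\le\E[\Phi(X_t)]$.

In case $(i)$, Jensen's inequality for the convex function $\Phi-\kappa|x|^2/2$ gives $\E[\Phi(X_t)]\le h(Z_1)-\kappa(1-t)v/2$. So
\[
(1-t)N(Z_0)+tN(Z_1)\le N(Z_1)\,e^{-\kappa(1-t)v/d}.
\]
The two sides agree at $t=1$, and we compare their derivatives there. In case $(ii)$, the same function is concave, so $\E[\Phi(X_t)]\le h(Z_0)+\kappa tv/2$ and we argue at $t=0$. The Gaussian case follows from $N(\mathcal N_d(0,\sigma^2I))=2\pi e\sigma^2$.
\end{proof}

The next example shows that stretched Brownian motion cannot replace the entropic interpolation.

\begin{example}\label{ex:bass}
Let $d=1$ and let $B$ be a Brownian motion starting from $0$. For $\omega$ smooth and compactly supported, let $g$ satisfy $g'(x)=\exp(\int_0^x\omega)$ and let $G(t,x)=\E[g(x+B_{1-t})]$. Then $M_t=G(t,B_t)$ is the stretched Brownian motion between its marginals \cite{BBHK}, it has finite cost, and
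\[
h(M_t)=\tfrac12\log(2\pi et)+\E[\log\partial_xG(t,B_t)].
\]
The function $q=\partial_x\log\partial_xG$ satisfies $q(1,\cdot)=\omega$,
\[
(\partial_t+\tfrac12\partial_x^2)\log\partial_xG=-\tfrac12q^2\quad\text{and}\quad(\partial_t+\tfrac12\partial_x^2)(q^2)=(\partial_xq)^2-2q^2\partial_xq.
\]
After a Gaussian integration by parts, the second derivative of $h(M_t)$ at $t=1$ equals
\[
-\tfrac12-\tfrac12\E[\omega'(B_1)^2]+\tfrac13\E[B_1\,\omega(B_1)^3].
\]
It is positive when $\omega$ is a large multiple of a nonzero nonnegative function supported in $(0,+\infty)$. Then $h(M_t)$ and $N(M_t)$ are strictly convex near $t=1$.
\end{example}

\subsection{Approximation by periodic diffusions}

For $\varepsilon>0$, let $\mu_\varepsilon=\mu*\mathcal N_d(0,\varepsilon I)$ and $\nu_\varepsilon=\nu*\mathcal N_d(0,3\varepsilon I)$. Let $Y\in\cX(\mu,\nu)$ have rate $\alpha$. We enlarge the space with an independent standard Gaussian vector $G$, known at time $0$, and an independent Brownian motion $W$. Then
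\begin{equation}\label{Yeps}
Y^\varepsilon_t=Y_t+\sqrt\varepsilon\,G+\sqrt{2\varepsilon}\,W_t
\end{equation}
belongs to $\cX(\mu_\varepsilon,\nu_\varepsilon)$ and has rate $\alpha+\varepsilon I$. Its cost is finite and not greater than $\cC(Y)+d\varepsilon$. Hence
\begin{equation}\label{Veps}
V(\mu_\varepsilon,\nu_\varepsilon)<+\infty\quad\text{and}\quad V(\mu_\varepsilon,\nu_\varepsilon)\le V(\mu,\nu)+d\varepsilon.
\end{equation}

Theorem \ref{thm:main} $(i)$ will follow from the next proposition and from a compactness lemma.

\begin{prop}\label{prop:approx}
Let $\mu,\nu\in\mathcal P_2(\R^d)$ be such that $\mu\le_{cx}\nu$ and let $\varepsilon>0$. For all large enough $L$, there exists a periodic diffusion $X$ with period $L$ such that $X_0\sim\mu_\varepsilon$, the law of $X_1$ agrees with $\nu_\varepsilon$ modulo $L\Z^d$, and
\[
\cC(X)\le V(\mu_\varepsilon,\nu_\varepsilon),\qquad W_2(\mathrm{Law}(X_1),\nu_\varepsilon)\le\varepsilon,\qquad N(X_t)\ge(1-t)N(\mu)+tN(\nu)-\varepsilon
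\]
for all $t\in[0,1]$.
\end{prop}

\begin{lemma}\label{lem:compact}
Let $(X^n)_{n\in\N^*}$ be periodic diffusions with arbitrary periods and rates $A^n_t=a_n(t,X_t^n)$. For each $n$, $t\mapsto\Cov(X^n_t)$ is convex. If $\sup_n\E[|X_1^n|^2]<+\infty$, then there exists a continuous square integrable martingale $(X_t)_{t\in[0,1]}$ with rate $A$ such that, along a subsequence,
\[
\big((X^n_t,A_t^n)_{t\in[0,1)},X_1^n\big)\longrightarrow\big((X_t,A_t)_{t\in[0,1)},X_1\big)
\]
in law, for the topology of locally uniform convergence on $[0,1)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:compact}]
Let $\xi\in\R^d\setminus\{0\}$. By \eqref{La} below and $\partial_ka=-a(\partial_kD^2w)a$, the function $f=\xi\cdot a\xi$ satisfies $0\le\cL f\le Sf$ and $a\nabla f\cdot\nabla f\le Sf^2$. By Proposition \ref{prop:flow} $(ii)$, the process $Z_t^n=\xi\cdot A^n_t\xi$ therefore solves
\[
dZ_t^n=Z_t^n\,(\beta^n_t\,dt+\sigma_t^n\cdot dB_t)\quad\text{with}\quad0\le\beta^n_t\le\frac{2d}s\quad\text{and}\quad|\sigma^n_t|^2\le\frac{4d}s.
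\]
So $\E[A_t^n]$ is nondecreasing in $t$, which is the convexity of the covariance. In particular $2\,\E[\tr A_0^n]\le\E[|X_1^n|^2]$.

For $T<1$, the processes $\log(Z^n/Z^n_0)$ have uniformly bounded drift and diffusion coefficients on $[0,T]$. So $(Z^n)$ is tight in $C([0,T])$. By polarisation $(A^n)$ is tight, and then so is $(X^n)$. Let $((X_t,A_t)_{t<1},\zeta)$ be a limit in law along a subsequence. By uniform integrability, $X_t$ is the conditional expectation of the square integrable variable $\zeta$ given $(X_\tau,A_\tau)_{\tau\le t}$. Limits in law of continuous local martingales are local martingales (Section IX.1 \cite{JS}). Applied to $X^n\otimes X^n-2\int_0^\cdot A^n_t\,dt$, this shows that $X$ has rate $A$.

It remains to exclude a jump at time $1$. By \eqref{conc}, $\E[1\wedge|X_1^n-X_t^n|]\le\E[1\wedge C\sqrt{s\tr A_t^n}]$. In the limit, $\E[1\wedge|\zeta-X_t|]\le C\sqrt{s\,\E[\tr A_t]}$. Since $\E[\tr A_t]$ is integrable on $[0,1)$, the right-hand side has lower limit $0$ as $t\to1$. So $\zeta$ is the almost sure limit $X_1$ of $X_t$.
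\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Let $X^L$ be given by Proposition \ref{prop:exist} for $(\mu_\varepsilon,\nu_\varepsilon)$ and the period $L$. By Proposition \ref{prop:verif}, $\cC(X^L)\le V(\mu_\varepsilon,\nu_\varepsilon)$. By \eqref{coercive} and \eqref{Veps}, $\E[|X_1^L|^2]$ is bounded. So $X_1^L\in[-L/2,L/2)^d$ with probability tending to $1$, and $X_1^L$ converges in law to $\nu_\varepsilon$ as $L\to+\infty$.

Let us show that the second moments converge. Take a sequence of periods along which $\E[|X_1^L|^2]$ tends to its upper limit $M$, and along which Lemma \ref{lem:compact} provides a limit $X\in\cX(\mu_\varepsilon,\nu_\varepsilon)$. We have
\[
\cC(X^L)=\E\left[\int_0^1\big(\ell(A^L_t)-\tfrac12\tr A_t^L\big)\,dt\right]+\frac14\E[|X_1^L|^2-|X_0^L|^2].
\]
The function $\ell-\frac12\tr$ is lower semicontinuous and bounded from below. By Fatou's lemma,
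\[
V(\mu_\varepsilon,\nu_\varepsilon)\ge\cC(X)+\tfrac14\big(M-\E[|X_1|^2]\big)\ge V(\mu_\varepsilon,\nu_\varepsilon)+\tfrac14\big(M-\E[|X_1|^2]\big).
\]
So $M\le\int|y|^2\,\nu_\varepsilon(dy)$, and the law of $X^L_1$ tends to $\nu_\varepsilon$ for $W_2$.

Let $h_\T(Z)$ be the entropy of $Z$ modulo $L\Z^d$, and let $K\in\Z^d$ be such that $Z-LK\in[-L/2,L/2)^d$. If $Z$ is square integrable and $h_\T(Z)$ is finite, then $h(Z)-h_\T(Z)$ is the Shannon entropy of $K$ conditional on $Z-LK$. It is nonnegative. For fixed $Z$ it tends to $0$ as $L\to+\infty$, because $\E[|K|^2]\le4\E[|Z|^2]/L^2$. The measures $\mu_\varepsilon$ and $\nu_\varepsilon$ have smooth positive densities modulo $L\Z^d$, so Proposition \ref{prop:torus} gives
\[
N(X_t^L)\ge e^{2h_\T(X_t^L)/d}\ge(1-t)\,e^{2h_\T(\mu_\varepsilon)/d}+t\,e^{2h_\T(\nu_\varepsilon)/d}.
\]
The right-hand side tends uniformly in $t$ to $(1-t)N(\mu_\varepsilon)+tN(\nu_\varepsilon)$. We conclude since convolution does not decrease the entropy.
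\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} $(i)$ and of the last assertion]
Let $X^n$ be given by Proposition \ref{prop:approx} with $\varepsilon_n=1/n$. The laws of $X_0^n$ and $X_1^n$ tend to $\mu$ and $\nu$ for $W_2$. Let $X\in\cX(\mu,\nu)$ be a limit given by Lemma \ref{lem:compact}. Along the corresponding subsequence, Fatou's lemma and \eqref{Veps} give
\begin{equation}\label{costs}
V(\mu,\nu)\le\cC(X)\le\liminf_{n\to+\infty}\cC(X^n)\le\limsup_{n\to+\infty}\cC(X^n)\le V(\mu,\nu).
\end{equation}
The variables $|X_1^n|^2$ are uniformly integrable, hence so are the $|X_t^n|^2$. Therefore $\Cov(X_t^n)\to\Cov(X_t)$, and the limit is convex in $t$. The relative entropy with respect to a Gaussian law is lower semicontinuous, so $N(X_t)\ge\limsup_nN(X_t^n)$. This proves $(i)$.

Let now $\mu=\delta_0$ and $\nu=\mathcal N_d(0,I)$, for which $V(\mu,\nu)<+\infty$. If $X\in\cX(\mu,\nu)$ has a convex covariance, as does the minimiser found in Section \ref{sec:example}, then $\Cov(X_t)\le tI$. Gaussian laws maximise the entropy under this constraint. So $N(X_t)^p\le t^pN(\nu)^p<(1-t)N(\mu)^p+tN(\nu)^p$ for all $t\in(0,1)$ and $p>1$.
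\end{proof}

\begin{rk}\label{rk:finite}
Suppose that $\nu$ is centred and not carried by a hyperplane, and let $\nu^\delta$ be its image by $y\mapsto(1+\delta)y$. Then $V(\mu,\nu^\delta)<+\infty$ for all $\mu\le_{cx}\nu$ and $\delta>0$.

To see it, let us first check that $\mu\le_{cx}\nu'\le_{cx}\nu''$ implies
\begin{equation}\label{monotone}
V(\mu,\nu'')\le V(\mu,\nu')+\frac12\int|y|^2\,(\nu''-\nu')(dy).
\end{equation}
Let $X^n$, associated with $\psi_n$, be the above sequence for $(\mu,\nu'')$. By \eqref{verif}, $\cC(X^n)=\int u^{\psi_n}(0,\cdot)\,d\mu_{\varepsilon_n}-\int\psi_n\,d\nu''_{\varepsilon_n}$. As $\psi_n+|y|^2/2$ is convex, replacing $\nu''$ by $\nu'$ decreases this expression by at most the last term of \eqref{monotone}. The result is not greater than $V(\mu_{\varepsilon_n},\nu'_{\varepsilon_n})$ by \eqref{verif}. Then \eqref{Veps} and \eqref{costs} give \eqref{monotone}.

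The set $\{\int g(y)\,y\,\nu(dy)\mid0\le g\le1\}$ is convex, symmetric and spans $\R^d$, so it contains a centred cube $Q$. Any convex $f$ with $f\ge f(0)=0$ is bounded by $\int f\,d\nu$ on this set. Hence a uniform variable $U$ on $Q$ is dominated by $\nu$ in the convex order. With $Z,Z'\sim\nu$ and $U$ independent, $Z+\delta U\le_{cx}Z+\delta Z'\le_{cx}(1+\delta)Z$. By \eqref{monotone}, it suffices to reach the law of $Z+\delta U$ at finite cost. We do so by adding to an element of $\cX(\mu,\nu)$ an independent martingale with coordinates proportional to $F(W^i_t/\sqrt{2-t})-1/2$, where $F$ is the standard Gaussian distribution function.
\end{rk}

\section{On the uniqueness of the interpolation}\label{sec:uniqueness}

Let $\mu\le_{cx}\nu$ be such that $V(\mu,\nu)<+\infty$. To pass from \eqref{main} to concavity, we need to know that the restriction of a minimiser to a subinterval is the martingale given by Theorem \ref{thm:main} $(i)$ for its own marginals. We keep the convergent sequence $(X^n)$ of the proof of that statement, its coefficients $a_n$, its rates $A^n$ and its limit $X$.

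\begin{prop}\label{prop:unique}
If $Y\in\cX(\mu,\nu)$ satisfies $\cC(Y)=V(\mu,\nu)<+\infty$, then $Y$ has the same law as $X$.
\end{prop}

\begin{proof}
Let $\alpha$ be the rate of $Y$. It is positive definite $dt\otimes\PP$-almost everywhere, since $\cC(Y)$ is finite. Let $Y^n=Y^{\varepsilon_n}$ be defined by \eqref{Yeps}. The martingales $Y^n$ and $X^n$ have the same initial law, and the same terminal law modulo the period. By \eqref{verif} and \eqref{costs},
\[
\E\left[\int_0^1\ell\big(a_n(t,Y_t^n)^{-1}(\alpha_t+\varepsilon_nI)\big)\,dt\right]=\cC(Y^n)-\cC(X^n)\le V(\mu,\nu)+d\varepsilon_n-\cC(X^n)\longrightarrow0.
\]
So the eigenvalues of $a_n(t,Y_t^n)^{-1}(\alpha_t+\varepsilon_nI)$ tend to $1$ in measure, and
\begin{equation}\label{inmeasure}
a_n(t,Y_t^n)\longrightarrow\alpha_t\quad\text{in $dt\otimes\PP$-measure}.
\end{equation}

By L\'evy's theorem, $B=\int_0^\cdot(2\alpha_t)^{-1/2}\,dY_t$ is a Brownian motion. We realise $X^n$ as the strong solution driven by $B$ with $X_0^n=Y_0^n$. Let $T<1$. It is enough to show that $\sup_{t\le T}|X_t^n-Y_t^n|\to0$ in probability.

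For $K>1$, let $\sigma_n$ be the first time at which $A^n_t$ has an eigenvalue outside $(1/K,K)$. We claim that
\begin{equation}\label{exit}
\lim_{K\to+\infty}\sup_n\PP(\sigma_n\le T)=0.
\end{equation}
Indeed, $\sup_{t\le T}\tr A_t^n$ is tight by Lemma \ref{lem:compact}. The martingale $\log\det A^n$ has a quadratic variation with density at most $2dS\le4d^2/s$, so its oscillation on $[0,T]$ is tight. Moreover $\E[\int_0^1|\log\det A_t^n|\,dt]$ is bounded, by \eqref{coercive} and \eqref{costs}. So $\sup_{t\le T}|\log\det A_t^n|$ is tight, which proves \eqref{exit}.

Fix $K$. Let $\tau_n$ be the minimum of $T$, $\sigma_n$ and the first time at which $|X^n_t-Y^n_t|$ reaches $c\sqrt{(1-T)/K}$. For $t<\tau_n$, we apply Proposition \ref{prop:flow} $(iii)$ at $(t,X_t^n)$. On the segment $[X^n_t,Y^n_t]$, it gives $I/(4K)\le a_n(t,\cdot)\le4KI$ and a Lipschitz bound for $\sqrt{a_n(t,\cdot)}$ which depends only on $d$, $K$ and $T$. We have
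\[
d(X^n_t-Y^n_t)=\Big(\sqrt{2a_n(t,X_t^n)}-\sqrt{2a_n(t,Y_t^n)}\Big)dB_t+\Big(\sqrt{2a_n(t,Y_t^n)}-\sqrt{2\alpha_t}\Big)dB_t-\sqrt{2\varepsilon_n}\,dW_t.
\]
Before $\tau_n$, the squared norm of the second integrand is at most $C(K+\tr\alpha_t)$. By \eqref{inmeasure} and dominated convergence, its integral over $[0,\tau_n]$ tends to $0$ in expectation. Doob's inequality and Gronwall's lemma then give $\E[\sup_{t\le\tau_n}|X_t^n-Y^n_t|^2]\to0$. In particular $\PP(\tau_n<T\wedge\sigma_n)\to0$. We conclude with \eqref{exit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} $(ii)$]
Uniqueness is Proposition \ref{prop:unique}. Let $0\le t_0<t_1\le1$ and $X'_\lambda=X_{(1-\lambda)t_0+\lambda t_1}$ for $\lambda\in[0,1]$. This martingale has finite cost. Let us check that it minimises $\cC$ for its own marginals. Otherwise, after a linear change of time, there would exist a continuous martingale on $[t_0,t_1]$ with the same laws as $X$ at $t_0$ and $t_1$ and a larger value of $\E[\int_{t_0}^{t_1}\log\det A_t\,dt]$. We could insert it between $(X_t)_{t\le t_0}$ and $(X_t)_{t\ge t_1}$, drawing each piece conditionally on its starting point. This would produce an element of $\cX(\mu,\nu)$ with a cost smaller than $V(\mu,\nu)$.

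By Proposition \ref{prop:unique}, $X'$ has the law of the martingale given by Theorem \ref{thm:main} $(i)$ for the laws of $X_{t_0}$ and $X_{t_1}$. Hence
\[
\forall\lambda\in[0,1],\quad N(X_{(1-\lambda)t_0+\lambda t_1})\ge(1-\lambda)N(X_{t_0})+\lambda N(X_{t_1}).\qedhere
\]
\end{proof}

\section{Appendix}\label{sec:appendix}

This section is devoted to Proposition \ref{prop:flow}. We start with a parabolic form of the third order estimate of Calabi \cite{Calabi}. Loftin and Tsui \cite{LT} use a similar estimate for the affine normal flow.

\begin{lemma}\label{lem:calabi}
Let $w$ be a smooth solution of \eqref{flow} with $D^2w>0$. Then
\begin{equation}\label{La}
0\le\cL a\le Sa\qquad\text{and}\qquad\cL S\ge\frac{S^2}{2d}.
\end{equation}
\end{lemma}

\begin{proof}
A linear change of the space variable preserves both statements and only adds a constant to \eqref{flow}. So we may compute at a point where $D^2w=I$. At this point, let
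\[
R_{ij}=w_{ikl}w_{jkl},\qquad T_{ijkl}=w_{ijp}w_{klp},\qquad P=w_{ijkl}T_{ijkl},\qquad\Theta=T_{ijkl}T_{ikjl}.
\]
With $|\cdot|$ the Euclidean norm of tensors, we have $R\ge0$, $\tr R=S$, $|T|^2=|R|^2\ge S^2/d$ and $\Theta\le|T|^2$.

Differentiating $\cL w_i=0$, we get $\cL w_{ij}=a^{kp}a^{lq}w_{ikl}w_{jpq}$ everywhere. At the chosen point, it follows that $\cL a=-R+2R=R$, which proves the first statement. One more differentiation gives
\[
\cL w_{ijk}=w_{ijpq}w_{kpq}+w_{ikpq}w_{jpq}+w_{jkpq}w_{ipq}-2w_{ipq}w_{jqr}w_{krp}.
\]
We now apply $\cL$ to the product $S=a^{ip}a^{jq}a^{kr}w_{ijk}w_{pqr}$ of five factors. The terms in which $\cL$ acts on a single factor add up to $3|R|^2+2(3P-2\Theta)$. Since $\partial_la^{ij}=-w_{ijl}$, the terms in which two factors are differentiated add up to $2(|D^4w|^2-6P+3\Theta)$. Hence
\[
\cL S=2|D^4w|^2-6P+2\Theta+3|R|^2.
\]
The symmetric tensor $T'_{ijkl}=T_{ijkl}+T_{ikjl}+T_{iljk}$ satisfies $w_{ijkl}T'_{ijkl}=3P$ and $|T'|^2=3|R|^2+6\Theta$. Therefore
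\[
\cL S=2\left|D^4w-\tfrac12T'\right|^2+\tfrac32|R|^2-\Theta\ge\tfrac12|R|^2\ge\frac{S^2}{2d}.\qedhere
\]
\end{proof}

We also need the long time existence theorem of Cao \cite{Cao}. On a compact K\"ahler manifold $(M,\omega)$ of complex dimension $d$ and for any smooth real function $f$, the equation
\[
\partial_s\varphi=\log\frac{(\omega+i\partial\bar\partial\varphi)^d}{\omega^d}+f,\qquad\varphi(0,\cdot)=0,
\]
has a unique smooth solution on $[0,+\infty)\times M$ with $\omega+i\partial\bar\partial\varphi>0$. The real version is studied in \cite{PT}.

\begin{proof}[Proof of Proposition \ref{prop:flow}]
\emph{Smooth data.} Let $\psi$ be smooth with $I+D^2\psi>0$. We apply Cao's theorem on $\mathbb C^d/(L\Z^d+iL\Z^d)$, with $\omega=i\partial\bar\partial(\psi(x)+|x|^2/2)$ and $f=\log\det(I+D^2\psi)$, where $x$ is the real part of the variable. By uniqueness, $\varphi$ does not depend on the imaginary part. Then $u^\psi(t,x)=\psi(x)+\varphi(1-t,x)$ is the desired function, and it is smooth up to $t=1$. The inequality in $(i)$ follows from the maximum principle. So does $(ii)$: $S$ is bounded near $t=1$ and satisfies \eqref{La}, while $2d/(1-t)$ satisfies the corresponding equality and tends to $+\infty$.

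Let us prove $(iii)$. The function $\widetilde w(\theta,z)=s^{-1}w(t+s\theta,x+\sqrt s\,a(t,x)^{1/2}z)-\theta\,m(t,x)$ solves \eqref{flow}. Its Hessian $g$ is the inverse of the matrix \eqref{rescale}, and $g(0,0)=I$. For $|\theta|\le1/2$, $(ii)$ gives
\[
\forall\xi,\zeta\in\R^d,\quad|D^3\widetilde w[\xi,\zeta,\zeta]|\le2\sqrt d\,(\xi\cdot g\xi)^{1/2}(\zeta\cdot g\zeta).
\]
We argue as for self-concordant functions \cite{NN}. Let $J$ be the largest interval containing $0$ in $[-1/2,1/2]$ on which $I/2\le g(\theta,0)\le2I$, and let $\theta\in J$. For a unit vector $\xi$, the function $\lambda\mapsto(\xi\cdot g(\theta,\lambda\xi)\xi)^{-1/2}$ is $\sqrt d$-Lipschitz, hence at least $1/2$ for $|\lambda|\le c_0=1/(6\sqrt d)$. On this range, $\lambda\mapsto\log(\zeta\cdot g(\theta,\lambda\xi)\zeta)$ is $4\sqrt d$-Lipschitz. So $I/4\le g\le4I$ on $J\times\{|z|\le c_0\}$.

On this set, $D^3\widetilde w$ and $\partial_\theta\partial_k\widetilde w=-\widetilde a:D^2\partial_k\widetilde w$ are bounded by $C$. We compare $g$ with difference quotients of $\nabla\widetilde w$ with step $\delta\le c_0/2$. For $\theta,\theta'\in J$ and $|z|\le c_0/2$, this gives $|g(\theta,z)-g(\theta',z)|\le C(\delta+|\theta-\theta'|/\delta)$, hence
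\[
|g(\theta,z)-g(\theta',z)|\le C|\theta-\theta'|^{1/2}.
\]
So $J$ contains $[-2c,2c]$ for some $c\in(0,c_0/4]$ depending only on $d$, and $\widetilde a$ has a H\"older norm at most $C$ on $\{|\theta|\le2c,|z|\le2c\}$. On this set, the functions $\partial_k\widetilde w-\partial_k\widetilde w(0,0)$ are bounded by $C$ and are annihilated by $\partial_\theta+\widetilde a:D^2$. Repeated use of the interior Schauder estimates yields $(iii)$.

\emph{General data.} Let us first bound $D^2w(t,x)$ from above and below in terms of $d$, $L$ and $s$ only, still for smooth data. For a unit vector $\xi$, let $p(\lambda)=(\xi\cdot D^2w(t,x+\lambda\xi)\xi)^{-1/2}$. By $(ii)$, $p$ is $\Lambda$-Lipschitz with $\Lambda=\sqrt{d/(2s)}$. Since $u^\psi(t,\cdot)\in\cK$ is $\sqrt dL$-Lipschitz, the mean of $p^{-2}$ on $[0,l]$ with $l=4\sqrt dL$ lies in $[1/2,3/2]$. The lower bound gives $p(0)\le\sqrt2+\Lambda l$. The upper bound and $p(\lambda)\le p(0)+\Lambda\lambda$ give $p(0)(p(0)+\Lambda l)\ge2/3$. Together with $(iii)$, these estimates bound all derivatives of $u^\psi$ on compact subsets of $(-\infty,1)\times\T$, uniformly in $\psi$.

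Any $\psi\in\cK$ is the uniform limit of smooth functions $\psi_n$ with $I+D^2\psi_n>0$, obtained by mollifying $(1-1/n)\psi$. By the inequality in $(i)$, $u^{\psi_n}$ converges uniformly to a function $u^\psi$ which does not depend on the chosen sequence. By the bounds above, the convergence is locally smooth for $t<1$, and the limit has a positive definite Hessian $D^2w$. So \eqref{flow}, the inequality in $(i)$, $(ii)$ and $(iii)$ pass to the limit. The bounds on the derivatives pass to the limit as well, which gives the second assertion of $(i)$.
\end{proof}

\end{document}
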